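# Mutual information for two-layer networks of extensive width: An exact formula for general activations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Bayes-optimal learning curve of a two-layer network with Gaussian weights and equal readouts. The width $k$ is proportional to the input dimension $d$, the number of samples is proportional to the number of weights, and the activation is general, ReLU included. For $k/d\to\gamma>2$ and every sample ratio, the mutual information converges to the minimum of a potential in two scalar variables. The minimizer gives the generalization error and undergoes a discontinuous specialization transition. For $\gamma\le2$ we identify the limit outside a bounded interval of sample ratios. At all sample ratios we prove a version of the formula that contains one finite-size term. The main obstacle is the quadratic part of the network, a matrix of extensive rank whose rotational invariance is broken once the neurons specialize. We show that its posterior becomes log-concave after a change of variables, and compute its contribution by free probability.

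Let $A$ be a $k\times d$ matrix with independent $\mathcal N(0,1/d)$ entries and rows $A_1,\dots,A_k$. It defines a network, of which we observe $n$ noisy evaluations $\mathcal D_n=(x_j,y_j)_{j\le n}$:
$$
f_A(x)=\frac1{\sqrt k}\sum_{a=1}^k\sigma(A_a\cdot x),\qquad y_j=f_A(x_j)+\sqrt\Delta\,z_j. \tag{1}
$$
The variables $x_j\sim\mathcal N(0,I_d)$ and $z_j\sim\mathcal N(0,1)$ are independent. We ask how much information $\mathcal D_n$ carries about $A$, and how well $f_A$ can be predicted at a new input.

Barbier, Dia, Macris, Krzakala, Lesieur and Zdeborová [1] answered the corresponding questions for a rank-one matrix, and listed multi-layer networks among the problems that should come next. A wide network is harder because its Hermite expansion contains a matrix and a sequence of tensors, all of rank proportional to $d$ and all built from the same weights. We show that the tensors act on the matrix like Gaussian side information about $A$. We then solve the resulting matrix problem.

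## 1 Setting and main results

### 1.1 The network and a matrix channel

Put $N=kd$. Throughout, $d\to\infty$ with $k/d\to\gamma\in(0,\infty)$ and $n/N\to\alpha\in(0,\infty)$, and $\Delta>0$ is fixed. The activation $\sigma$ is locally Lipschitz, has a polynomially bounded derivative, and is not a polynomial of degree at most two. With $\mu_p=\mathbb E[\sigma(z)\mathrm{He}_p(z)]$ for $z\sim\mathcal N(0,1)$, set
$$
g(q)=\sum_{p\ge3}\frac{\mu_p^2}{p!}q^p,\qquad D(q)=g(1)-g(q)-(1-q)g'(q),\qquad q\in[0,1].
$$
Then $g'(1)\le\mathbb E\sigma'(z)^2<\infty$, and $D$ decreases to $D(1)=0$. We write $\|\cdot\|$ for Euclidean and Frobenius norms.

The formula involves the auxiliary observations
$$
Y=\sqrt\lambda\,S+G,\qquad U=\sqrt r\,A+G',\qquad\text{where } S=A^\top A. \tag{2}
$$
Here $G$ is a GOE matrix with off-diagonal variance $1/d$, $G'$ is a copy of $A$, and $A,G,G'$ are independent. Let $\iota_d(\lambda,r)=I(A;Y,U)/N$. Define
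$$
\mathfrak m(\lambda,r)=\inf_{\mathcal P}\lim_{d\to\infty}\frac1d\,\mathbb E\|S-\mathcal P(Y,U^\top U)\|^2,\qquad
\iota(\lambda,r)=\frac12\ln(1+r)+\frac1{4\gamma}\int_0^\lambda\mathfrak m(t,r)\,dt, \tag{3}
$$
where $\mathcal P$ runs over real polynomials in two non-commuting variables.

The inner limit is a finite sum over non-crossing Wick pairings. Thus $\mathfrak m$ is the error of a conditional expectation in free probability. It is the decreasing limit of explicit least-squares problems, one for each degree of $\mathcal P$, and it depends only on $(\gamma,\lambda,r)$.

For $r=0$ the model is rotationally invariant, and it is known [11] (see also [12]) that
$$
\lim_{d\to\infty}\iota_d(\lambda,0)=\iota_0(\lambda):=\frac1{2\gamma}\Big(\frac14+\iint\ln|x-y|\,\rho_\lambda(dx)\rho_\lambda(dy)\Big), \tag{4}
$$
where $\rho_\lambda$ is the limiting spectral law of $Y$. We use (4) only for the unspecialized phase.

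### 1.2 Main result

For $E\ge0$ and $q\in[0,1]$, put $s=\alpha/(\Delta+E)$ and define the potential
$$
i(E,q)=\iota\big(\mu_2^2s,\;s\,g'(q)\big)+\frac s2D(q)+\frac\alpha2\Big[\ln\Big(1+\frac E\Delta\Big)-\frac E{\Delta+E}\Big]. \tag{5}
$$

**Theorem 1 (Formula for the mutual information).** *If $\gamma>2$, then for every $\alpha>0$,*
$$
\lim_{d\to\infty}\frac1N I(A;\mathcal D_n)=F(\alpha):=\inf_{E\ge0,\;q\in[0,1]}i(E,q).
$$
*If $\gamma\le2$, the same holds for all $\alpha>\alpha_1$, for some finite $\alpha_1=\alpha_1(\gamma,\sigma,\Delta)$.*

Let $i_d$ be the potential (5) with $\iota_d$ in place of $\iota$.

**Theorem 2 (Reduction to the matrix channel).** *For all $\gamma,\alpha>0$, we have $I(A;\mathcal D_n)/N-\min i_d\to0$.*

Let $F_0(\alpha)$ be the minimum over $E$ of (5) at $q=0$, with $\iota_0(\mu_2^2s)$ as its first term.

**Corollary 3 (Specialization transition).** *For every $\gamma$ there is $\alpha_0>0$ such that $I(A;\mathcal D_n)/N\to F_0(\alpha)$ for $\alpha\le\alpha_0$. If $\gamma>2$, there is $\alpha_{\rm sp}\in[\alpha_0,\infty)$ with the following properties.*

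- *For $\alpha\le\alpha_{\rm sp}$, $F(\alpha)=F_0(\alpha)$.*
- *For $\alpha>\alpha_{\rm sp}$, $F(\alpha)<F_0(\alpha)$, and every minimizer of (5) has $q\ge\alpha_0/\alpha$.*

*In particular the order parameter $q$ jumps at $\alpha_{\rm sp}$.*

Let $\mathcal E_n=\mathbb E\big(f_A(x)-\mathbb E[f_A(x)\mid\mathcal D_n,x]\big)^2$ be the optimal error at a fresh input $x$.

**Corollary 4 (Generalization error).** *In each range of $\alpha$ where Theorem 1 or Corollary 3 identifies the limit, and for all but countably many such $\alpha$, the minimizers of the corresponding potential share one value $E_*$ of $E$, and $\mathcal E_n\to E_*$.*

### 1.3 Discussion

Write $\lambda=\mu_2^2s$ and $r=sg'(q)$. At an interior minimizer where $\iota$ is smooth, stationarity reads
$$
1-q=2\,\partial_r\iota(\lambda,r),\qquad E=\frac{\mu_2^2}{2\gamma}\,\mathfrak m(\lambda,r)+g(1)-g(q).
$$
So $1-q$ is the error on the weights in the channel (2). The generalization error is the error on the quadratic part plus the error on the higher-order part. The linear part has only $d$ parameters and does not appear. When $q=0$, the higher-order part acts as extra label noise. When $q>0$, it provides the side information $U$, and the optimal estimator of $S$ depends on two matrices that do not commute.

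The results have three limitations. The weights are Gaussian and the readouts are equal; both assumptions enter through invariance under $A\mapsto OA$, $O\in O(k)$. For $\gamma\le2$ and $\alpha_0<\alpha\le\alpha_1$, we do not prove that the limit exists: only the convergence of $\iota_d$ is missing, and $F$ remains an asymptotic upper bound. Finally, we make no claim about efficient algorithms for (1).

### 1.4 Relation to other works

The rank-one formula of [1] was extended to finite rank in [2] and to generalized linear models in [3]. Networks with a fixed number of hidden units are treated in [4]. With proportional width and only $n\asymp d$ samples, a network is equivalent to a linear model, as predicted in [5] and proved in [6]. With $n\asymp d^2$ samples, the quadratic activation was solved in [7, 8]. That model has no tensor part and no specialization.

General activations in our regime were studied by Barbier, Camilli, Nguyen, Pastore and Skerk [9], using a non-rigorous combination of replicas and spherical integrals. They predicted the unspecialized and specialized phases; see also [10]. Their setting allows more general priors and readouts. Our formula contains the two-parameter function (3) in place of a spherical integral, and we do not claim that the two formulas agree in the specialized phase when $\mu_2\ne0$.

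Several ideas in the proof come from earlier work. The passage from samples to a Gaussian channel combines a conditional central limit theorem, as in [15], with adaptive interpolation [13]. Joint concavity in the signal-to-noise ratios is used in [14]. Perturbation by weak side information is standard in [2, 3], and comparison of matrix-valued with scalar noise appears in the growing-rank analysis of [16]. That conditional expectations in convex matrix models are non-commutative functions is the subject of [17, 18].

The main new steps are the elimination of the tensors in the presence of an extensive-rank matrix (Lemma 6), and the change of variables that makes the matrix posterior convex (Lemma 7).

## 2 Two examples: ReLU networks and matrix–tensor factorization

For $\sigma(x)=\max(x,0)$ we have
$$
\mu_2^2=\frac1{2\pi},\qquad g(q)=\frac1{2\pi}\Big(\sqrt{1-q^2}+q\arcsin q-1-\frac{q^2}2\Big),\qquad g'(q)=\frac{\arcsin q-q}{2\pi}.
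$$
Theorem 1 and its corollaries therefore give the whole learning curve of this network when $\gamma>2$. Each choice of $\mathcal P$ in (3) gives an explicit upper bound on the mutual information, for every $\gamma$. For example, polynomials of degree one give
$$
\iota(\lambda,r)\le\frac12\ln(1+r)+\frac1{4\gamma}\ln\Big(1+\lambda\gamma\,\frac{1+2r}{(1+r)^2}\Big).
$$

The second example is an extensive-rank relative of the model in [1]. One observes $Y$ from (2), together with the tensor $\sqrt{\beta d}\sum_aA_a^{\otimes3}$ in standard Gaussian noise. For $\gamma>2$, Lemmas 6 and 7 below show that the mutual information per weight converges to
$$
\min_{q\in[0,1]}\Big\{\iota(\lambda,3\beta q^2)+\frac\beta2\,(1-3q^2+2q^3)\Big\}.
$$

## 3 Proofs

Constants $c,C>0$ do not depend on $d$. We put $W=\sqrt d\,A$, and $Z$ denotes fresh standard Gaussian noise.

We use the following facts about a signal $\zeta=\zeta(A)$ observed as $\Lambda^{1/2}\zeta+Z$, possibly along with other data [19]. The mutual information is concave and nondecreasing in the matrix $\Lambda\succeq0$, and its gradient is half the expected posterior covariance of $\zeta$. Independent observations add their matrices $\Lambda$. For $\Lambda=tI$, the derivative of the MMSE is $-\mathbb E\|\mathrm{Cov}\,\zeta\|^2$. In particular,
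$$
\tfrac t2\,\mathrm{mmse}(\zeta\mid\mathcal D,\sqrt t\zeta+Z)\le I(A;\sqrt t\zeta+Z\mid\mathcal D)\le\tfrac t2\,\mathrm{mmse}(\zeta\mid\mathcal D). \tag{6}
$$
Differentiating along the segment from $\zeta$ to $\zeta'$ gives
$$
|I(A;\zeta+Z)-I(A;\zeta'+Z)|\le\|\zeta-\zeta'\|_{L^2}\big(\|\zeta\|_{L^2}+\|\zeta'\|_{L^2}\big). \tag{7}
$$

**The polynomial model.** Fix a degree $L$ large enough that some $\mu_p$ with $3\le p\le L$ is nonzero. Set
$$
T_p=k^{-1/2}\sum_aA_a^{\otimes p},\qquad T'=\Big(\frac{\mu_p}{\sqrt{p!}}T_p\Big)_{3\le p\le L},\qquad T=\Big(\frac{\mu_2}{\sqrt2}T_2,\;T'\Big),
$$
$$
f^L_A(x)=\sum_{p=2}^L\frac{\mu_p}{p!\sqrt k}\sum_a\|A_a\|^p\,\mathrm{He}_p\Big(\frac{A_a\cdot x}{\|A_a\|}\Big).
$$
Then $\mathbb E_x[f^L_Af^L_{A'}]=\langle T(A),T(A')\rangle$. In the polynomial model, $f^L$ replaces $f$, the series $g$ and $D$ are truncated at degree $L$, and $A$ is conditioned on
$$
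\Theta=\{\|A\|_{\rm op}\le\sqrt\gamma+2\}.
$$
This set is convex and $O(k)$-invariant, and it has probability at least $1-e^{-cd}$. By convexity, Lipschitz functions of $W$ still satisfy Gaussian concentration [20]. Conditioning on $\Theta$ changes each mutual information below by $o(N)$. Indeed, revealing $1_\Theta$ costs at most $\ln2$, and (6) bounds the contribution of $\Theta^c$.

The Gram matrix of $(A_a^{\otimes j})_{a\le k}$ is the $j$-th entrywise power of $AA^\top$, so it has bounded operator norm on $\Theta$. Three facts on $\Theta$ follow:

- $\|T\|\le C$.
- Every nontrivial matrix flattening of $T_p$ has operator norm at most $Ck^{-1/2}$.
- $\sqrt N\,T$ is $C$-Lipschitz in $W$, by replacing one tensor factor at a time.

For a $k\times k$ matrix $R\succeq0$, define in the polynomial model
$$
J(\lambda,\beta,R)=\frac1N I\big(A;\;Y,\ \sqrt{\beta N}\,T'+Z,\ R^{1/2}W+Z'\big).
$$
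Thus $J(\lambda,0,rI)=\iota_d(\lambda,r)+o(1)$. Observing $\sqrt{sN}\,T+Z$ gives information $\varphi(s):=J(\mu_2^2s,s,0)$ per weight. Finally, let
$$
H_\Delta(m)=\tfrac12\ln(1+m/\Delta),\qquad c_\Delta(t)=\tfrac12\big(\Delta t-1-\ln(\Delta t)\big).
$$
We have $H_\Delta(m)=\min_{t>0}\{tm/2+c_\Delta(t)\}$, with the minimum at $t=1/(\Delta+m)$.

The theorems rest on four lemmas.

**Lemma 5 (From samples to a Gaussian channel).** *In the polynomial model, take $\alpha N+o(N)$ samples with noise variance $\Delta$ and $\alpha'N+o(N)$ samples with noise variance $\Delta'$, where $\alpha'\ge0$. Their mutual information per weight is*
$$
\min_{t,t'>0}\{\varphi(\alpha t+\alpha't')+\alpha c_\Delta(t)+\alpha'c_{\Delta'}(t')\}+o(1).
$$

**Lemma 6 (Tensors act as side information).** *In the polynomial model, locally uniformly in $\lambda,\beta\ge0$,*
$$
J(\lambda,\beta,0)=\min_{q\in[0,1]}\Big\{J\big(\lambda,0,\beta g'(q)I\big)+\frac\beta2D(q)\Big\}+o(1).
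$$

**Lemma 7 (The matrix channel).** *We always have $\limsup\iota_d\le\iota$. Moreover $\iota_d(\lambda,r)\to\iota(\lambda,r)$ in each of two cases: (a) $\gamma>2$; (b) $\lambda\le c_0(1+r)^{3/2}$, where $c_0=c_0(\gamma)>0$.*

**Lemma 8 (Weak side information).** *There is $C_1=C_1(\gamma)$ such that $\iota_d(\lambda,r)\ge\iota_d(\lambda,0)+r/2-C_1r^2$ for all $\lambda,r$ and all large $d$.*

The functions $\iota_d$ are uniformly Lipschitz, so their pointwise convergence is locally uniform.

**Proof of Theorem 2.** Let $u=\mu_1k^{-1/2}\sum_aA_a$, and decompose
$$
f_A(x)=b(x)+u\cdot x+f^L_A(x)+e_A(x),\qquad b(x)=\mathbb E_A[f_A(x)-u\cdot x-f^L_A(x)].
$$
Given $x$, the remainder $e_A(x)$ is $k^{-1/2}$ times a sum of $k$ independent centered terms. Since $\|A_1\|\to1$, we get $\limsup\mathbb Ee_A(x)^2\le\sum_{p>L}\mu_p^2/p!$. The function $b$ is known and can be subtracted from the labels.

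Round $u$ to a vector $\hat u\in(\eta/\sqrt d)\mathbb Z^d$. Its entropy is $O_\eta(d)=o(N)$. Subtracting $\hat u\cdot x_j$ from the labels therefore changes the mutual information by $o(N)$, since the two models are equivalent given $\hat u$. Apply (7) and let $\eta\to0$. The true and polynomial models then differ in mutual information per weight by at most $\varepsilon_L+o(1)$, where $\varepsilon_L\to0$ as $L\to\infty$.

The truncations of $g$ and $g'$ converge uniformly on $[0,1]$. Put
$$
\Phi_d(s)=\min_q\{\iota_d(\mu_2^2s,sg'(q))+sD(q)/2\}.
$$
Lemmas 5 and 6, followed by $L\to\infty$, show that in the true model with two noise levels the information per weight is
$$
\min_{t,t'>0}\{\Phi_d(\alpha t+\alpha't')+\alpha c_\Delta(t)+\alpha'c_{\Delta'}(t')\}+o(1). \tag{8}
$$
As $\Phi_d$ is nondecreasing, we may restrict to $t\le1/\Delta$. For $\alpha'=0$, the substitution $t=1/(\Delta+E)$ turns (8) into $\min i_d+o(1)$. ∎

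**Proof of Theorem 1.** For $\gamma>2$, combine Theorem 2 with Lemma 7(a).

Now let $\gamma$ be arbitrary and $\alpha$ large. If $q\ge1/2$ and $E\le1$, then $s\ge\alpha/(\Delta+1)$ and $r=sg'(q)\ge sg'(1/2)$. So $(\mu_2^2s,r)$ lies in the region of Lemma 7(b).

The Gaussian maximum-entropy bound gives $\iota_d(\lambda,r)\le\frac12\ln(1+r)+C\ln(1+\lambda)$. Hence both $i_d(0,1)$ and $i(0,1)$ are $O(\ln\alpha)$. On the other hand, drop the nonnegative first term of either potential. What remains is at least $\alpha H_\Delta(D(1/2))$ if $q\le1/2$, and at least $\alpha c_\Delta(1/(\Delta+1))$ if $E\ge1$. These bounds grow linearly in $\alpha$. So both infima are taken over $q\ge1/2$, $E\le1$, where $i_d\to i$ uniformly. ∎

**Proof of Corollary 3.** We have $g(q)\le qg'(q)/3$ and $g'(q)\le q^2g'(1)$. By Lemma 8,
$$
i_d(E,q)-i_d(E,0)\ge\frac s2\big(qg'(q)-g(q)\big)-C_1s^2g'(q)^2\ge sqg'(q)\Big(\frac13-C_1sq\,g'(1)\Big).
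$$
Take $\alpha_0=\Delta/(3C_1g'(1))$ and recall that $s\le\alpha/\Delta$. Every $q\in(0,\alpha_0/\alpha)$ is then strictly worse than $q=0$, also in the limit. Together with Theorem 2 and (4), this proves the first assertion and the lower bound on $q$.

Let $\gamma>2$, $\Phi=\lim\Phi_d$ and $\Phi^0(s)=\iota_0(\mu_2^2s)+sg(1)/2$. In the polynomial model,
$$
J(\lambda,0,0)+\frac\beta2\,\mathbb E\|T'\|^2-J(\lambda,\beta,0)=\frac12\int_0^\beta\mathbb E\big\|\mathbb E[T'\mid Y,\sqrt{bN}T'+Z]\big\|^2\,db.
$$
The right side is nondecreasing in $\lambda$ and in $\beta$, and $\mathbb E\|T'\|^2\to g(1)$ by (12) below. So $\Phi^0-\Phi\ge0$ is nondecreasing.

Now $F(\alpha)=\min_s\{\Phi(s)+\alpha c_\Delta(s/\alpha)\}$, and $F_0$ is the same expression with $\Phi^0$. The mixed derivative of $\alpha c_\Delta(s/\alpha)$ in $(\alpha,s)$ is negative, so the minimizers $s$ are nondecreasing in $\alpha$. Suppose $F(\alpha)=F_0(\alpha)$. Then some minimizer satisfies $\Phi(s)=\Phi^0(s)$, and hence so does every minimizer at a smaller $\alpha$. Thus $\{F=F_0\}$ is an interval, closed at its right end by continuity. It is bounded because $F(\alpha)=O(\ln\alpha)$, while $F_0(\alpha)\ge\alpha H_\Delta(g(1))$. ∎

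**Proof of Corollary 4.** It suffices to work along subsequences on which $\iota_d$ converges locally uniformly. Write $\Phi$ and $F$ for the resulting limits. In the stated ranges, this $F$ and its minimizers are those identified above.

The function $\Phi$ is concave, being a limit of functions $\varphi$. Writing it as an infimum of affine functions shows that $F$ is concave too. Let $F$ be differentiable at $\alpha$, and let $t=1/(\Delta+E_*)$ be a minimizer. Varying $\alpha$ at fixed $s=\alpha t$, and then varying $t$, gives
$$
F'(\alpha)=H_\Delta(E_*),\qquad \Phi'(\alpha t)=E_*/2. \tag{9}
$$
For the second identity, note that the concave function $\Phi$ is touched from below by a smooth function at $\alpha t$. In particular $E_*$ is unique.

By the maximum-entropy bound and Jensen's inequality, each sample after the $n$-th adds at most $H_\Delta(\mathcal E_n)$ to the information. Hence $F(\alpha+\delta)-F(\alpha)\le\delta H_\Delta(\liminf\mathcal E_n)$, and so $\liminf\mathcal E_n\ge E_*(\alpha)$.

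Conversely, let $F$ be differentiable at $\alpha-\delta$. Start from $(\alpha-\delta)N$ samples and add $\delta N$ samples with noise variance $\Delta'\ge\Delta$. By (8), (9) and concavity of $\Phi$, the information per weight grows by at most
$$
\delta H_{\Delta'}(E_*(\alpha-\delta))+o(1)\le\frac{\delta E_*(\alpha-\delta)}{2\Delta'}+o(1).
$$
At every stage the available data are a degraded version of $\mathcal D_n$. Also $f_A(x)-\mathbb E_Af_A(x)$ has bounded fourth moment, which bounds the derivative of its MMSE. By (6), each added sample therefore contributes at least $(\mathcal E_n-C/\Delta')/(2\Delta')$. Thus $\limsup\mathcal E_n\le E_*(\alpha-\delta)+C/\Delta'$. Let $\Delta'\to\infty$, and then $\delta\to0$ through points of differentiability. ∎

Lemmas 5 and 6 both use the following concentration estimate.

**Lemma 9 (Concentration).** *In the polynomial model, let $\mathcal D$ consist of at most $CN$ samples and an observation $\zeta(A)+Z$. Assume that $\|\zeta\|\le C\sqrt N$ and that $\zeta$ is $C$-Lipschitz in $W$. Then $\mathfrak i=\ln[p(\mathcal D\mid A)/p(\mathcal D)]$ has variance $O(N)$. If there are no samples, $\mathfrak i-\mathbb E\mathfrak i$ is sub-Gaussian with variance proxy $O(N)$.*

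*The same conclusions hold for the information that a further observation of this type carries about $A$, computed under the posterior given $\mathcal D$ and viewed as a function of $\mathcal D$.*

**Proof.** Without samples, and with $\tilde A$ integrated over the prior,
$$
\mathfrak i=Z\cdot\zeta(A)-\ln\mathbb E_{\tilde A}\exp\big(-\tfrac12\|\zeta(A)-\zeta(\tilde A)\|^2+Z\cdot\zeta(\tilde A)\big).
$$
This is $C\sqrt N$-Lipschitz in $Z$, and its mean over $Z$ is $C\sqrt N$-Lipschitz in $W$. Apply Gaussian concentration twice.

The samples add $V-\sum_jz_j^2/2$ to $\mathfrak i$, where
$$
V=-\ln\int\exp\Big(-\sum_j\frac{(y_j-f^L_{\tilde A}(x_j))^2}{2\Delta_j}\Big)\pi_0(d\tilde A)
$$
and $\pi_0$ is the posterior given $\zeta+Z$. We bound the three sources of variance in $V$.

- Removing sample $j$ lowers $V$ by an amount between $0$ and the average of $(y_j-f^L_{\tilde A}(x_j))^2/2\Delta_j$ under the posterior without that sample. By hypercontractivity, $\sup_{A\in\Theta}\mathbb E_x(f_A^L)^4\le C$. The Efron–Stein inequality gives variance $O(N)$ given $(A,Z)$.
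- $V$ is $C\sqrt N$-Lipschitz in the observation $\zeta+Z$, since its gradient is a difference of two posterior means of $\zeta$.
- $V$ is the posterior mean of the quadratic loss plus a relative entropy, so $\|\nabla_yV\|^2\le CV$. Also $\mathbb EV\le CN$ by Jensen's inequality. Changing $W$ to $W'$ changes the label vector by at most $C\|W-W'\|$ in $L^2$.

The last two points show that $\mathbb E[V\mid A,Z]$ is $C\sqrt N$-Lipschitz in $(W,Z)$, so $\mathrm{Var}\,V=O(N)$. The conditional information in the statement is the conditional expectation, given $\mathcal D$, of a difference of two information densities. Jensen's inequality transfers the bounds to it. ∎

**Proof of Lemma 5.** Let $\mathcal D$ consist of the first $j$ samples and $\sqrt{sN}\,T+Z$, with $s$ in a fixed bounded interval. Let $\pi$ be the posterior, and put
$$
I_j(s)=I(A;\mathcal D)/N,\qquad m=\mathrm{tr}\,\mathrm{Cov}_\pi T,\qquad m_j(s)=\mathbb Em=2I_j'(s).
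$$
Call a quantity *negligible* if its expected absolute value, integrated over $s$, tends to zero uniformly in $j$.

*Step 1: the posterior variance concentrates.* Since $m_j'=-N\,\mathbb E\|\mathrm{Cov}_\pi T\|^2$ and $m_j\le C$, the norm $\|\mathrm{Cov}_\pi T\|$ is negligible.

Next let $i(\mathcal D)$ be the conditional information in a further observation $\sqrt{\delta N}\,T+Z'$. By (6), $i(\mathcal D)\le\delta Nm/2$ and $\mathbb Ei\ge\delta Nm_j(s+\delta)/2$. Lemma 9 then gives
$$
\mathbb E|m-m_j(s)|=2\,\mathbb E(m_j(s)-m)_+\le2\big(m_j(s)-m_j(s+\delta)\big)+\frac C{\delta\sqrt N}.
$$
Taking $\delta=N^{-1/4}$ shows that $m-m_j(s)$ is negligible.

*Step 2: the information in one sample.* Put $h_A=f^L_A-\mathbb E_\pi f^L$ and $\bar T=\mathbb E_\pi T$. Then
$$
\mathbb E_xh_A^2=\|T\|^2-2\langle T,\bar T\rangle+\|\bar T\|^2
$$
has posterior mean $m$. The term $\|T\|^2$ concentrates under the prior, and $\mathrm{Var}_\pi\langle T,\bar T\rangle\le C\|\mathrm{Cov}_\pi T\|$. So $\mathbb E_xh_A^2-m$ is negligible. For two independent posterior samples $A,A'$, the product $\mathbb E_xh_Ah_{A'}$ is also negligible, since its posterior mean square is $\|\mathrm{Cov}_\pi T\|^2$.

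The functions $h_A$ and $h_A-h_{A'}$ are sums of Wiener chaoses of order at most $L$. Their kernels are bounded, and all nontrivial flattenings have operator norm $O(k^{-1/2})$. All their nontrivial contractions therefore tend to zero. By the Nualart–Peccati and Peccati–Tudor theorems [21], such sums are asymptotically Gaussian; arguing along subsequences makes this uniform. Expanding the square, we find that
$$
\mathbb E_x\big|\mathbb E_\pi e^{\mathrm i\theta h_A(x)}-e^{-\theta^2m/2}\big|^2
$$
is negligible for each real $\theta$.

Let $p_x$ be the density of $h_A(x)+\sqrt{\Delta_{j+1}}\,z$ under $\pi$, and let $p_0$ be the density of $\mathcal N(0,m+\Delta_{j+1})$. By Plancherel's identity, $\mathbb E_x\|p_x-p_0\|_{L^2}^2$ is negligible. Both densities are bounded and $\mathbb E_x\int y^4p_x\le C$. Splitting the integral at $|y|=K$ gives
$$
\mathbb E_x\mathrm{KL}(p_x\|p_0)\le C_K\,\mathbb E_x\|p_x-p_0\|_{L^2}+C/K^2,
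$$
so this too is negligible. Given $\mathcal D$, the next sample carries information exactly $H_{\Delta_{j+1}}(m)-\mathbb E_x\mathrm{KL}(p_x\|p_0)$. Consequently
$$
N\big(I_{j+1}(s)-I_j(s)\big)-H_{\Delta_{j+1}}(m_j(s))\quad\text{is negligible.} \tag{10}
$$

*Step 3: interpolation.* Let $n$ be the total number of samples. Starting from $s_n=u\in[0,\eta]$, define $s_{j-1}=s_j+t_j/N$. We use two choices of $t_j\in(0,1/\Delta_j]$: constants, or $t_j=1/(\Delta_j+m_{j-1}(s_j))$.

Since $m_{j-1}$ is continuous and nonincreasing, both choices satisfy $s_j(u')-s_j(u)\ge u'-u$ for $u'\ge u$. Negligible quantities evaluated at $s_j(u)$ therefore have vanishing average over $u$. This applies to (10) and to $m_j(s)-m_j(s+C/N)$. Telescoping gives
$$
I_n(u)=\varphi\Big(u+\frac1N\sum_jt_j\Big)+\frac1N\sum_j\Big[H_{\Delta_j}(m_{j-1}(s_j))-\frac{t_j}2m_{j-1}(s_j)\Big]+\varepsilon(u),
$$
where the average of $|\varepsilon(u)|$ over $[0,\eta]$ tends to zero.

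Each bracket is at most $c_{\Delta_j}(t_j)$, so constant $t_j$ give the upper bound. For the second choice each bracket equals $c_{\Delta_j}(t_j)$, and convexity of $c_\Delta$ and $c_{\Delta'}$ gives the lower bound. Finally $I_n$ and $\varphi$ are uniformly Lipschitz, so we may let $\eta\to0$. ∎

**Proof of Lemma 6.** By Lipschitz continuity it suffices to fix $\lambda$ and $\beta>0$. We omit $\lambda$ from the notation and put $\jmath(r)=J(0,rI)$. The function $J(\beta,R)$ is jointly concave. Let
$$
\psi=\min_q\{\jmath(\beta g'(q))+\beta D(q)/2\}.
$$

*Step 1: two consequences of invariance.* The first is that, if $R$ has eigenvalues $b_1,\dots,b_k$, then
$$
J(0,R)\ge\frac1k\sum_i\jmath(b_i). \tag{11}
$$
To prove this, let $\mathfrak E(R)=\mathbb E(A-M)(A-M)^\top$, where $M$ is the posterior mean in the channel $(0,R)$. By $O(k)$-invariance, $\mathfrak E(uI)=2\jmath'(u)I$. Put $R_u=\min(R,u)$, and let $\Pi_u$ project on the eigenvalues of $R$ above $u$. Since $R_u\preceq uI$, we have $\mathfrak E(R_u)\succeq\mathfrak E(uI)$. Thus
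$$
\frac d{du}J(0,R_u)=\frac1{2k}\mathrm{tr}\big(\Pi_u\mathfrak E(R_u)\big)\ge\frac{\mathrm{tr}\,\Pi_u}k\,\jmath'(u).
$$
Integrating over $u$ proves (11).

For the second, write $\mathcal G(X)=k^{-1}\sum_{a,b}g(X_{ab})$. If $\|X\|_{\rm op}\le C$ and the law of $X$ is invariant under orthogonal conjugation, then
$$
\mathbb E\,|\mathcal G(X)-g(\mathrm{tr}X/k)|\to0. \tag{12}
$$
Indeed, by concentration on the sphere, $X_{ab}-\delta_{ab}\mathrm{tr}X/k$ is $O(k^{-1/2})$ in every $L^p$, and $g$ vanishes to third order at zero. Note also that $\langle T'(A),T'(A')\rangle=\mathcal G(AA'^\top)$. In particular $\mathbb E\|T'\|^2\to g(1)$.

*Step 2: the upper bound.* Fix $q$. Choose $r\in[\beta g'(q),\beta g'(q)+N^{-1/2}]$ such that $\mathbb E\|\mathrm{Cov}\,W\|^2\le CN^{3/2}$ in the channel $(0,rI)$. This is possible because the integral of this quantity over $r$ is $O(N)$.

Let $M$ be the posterior mean and $\bar q=\mathbb E\|M\|^2/k$. The variable $\langle A,M\rangle/k$ has posterior mean $\|M\|^2/k$, and posterior variance at most $C\|\mathrm{Cov}\,W\|/N$, whose expectation tends to zero. The pair $(A,M)$ has the same law as $(OA,OM)$. By (12) and Jensen's inequality, the estimator $T'(M)$ has error
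$$
\mathbb E\big[\mathcal G(AA^\top)-2\mathcal G(AM^\top)+\mathcal G(MM^\top)\big]\le g(1)-g(\bar q)+o(1).
$$
The tangent plane to $J$ at $(0,rI)$ now gives
$$
J(\beta,0)\le\jmath(r)-\frac r2(1-\bar q)+\frac\beta2\big(g(1)-g(\bar q)\big)+o(1).
$$
Use $g(\bar q)\ge g(q)+g'(q)(\bar q-q)$. The terms in $\bar q$ cancel, leaving $J(\beta,0)\le\jmath(\beta g'(q))+\beta D(q)/2+o(1)$.

*Step 3: a perturbed posterior.* Fix $0<\delta\ll\eta<1$. At a point $\mathbf p=(\beta',R')$, write $m_T(\mathbf p)=\mathrm{mmse}(T')$ and $m_W(\mathbf p)=\mathrm{mmse}(W)/N$. Both are bounded, and both are nonincreasing along the ray $t\mapsto t(\beta,\eta I)$. So there is $t\in[1-\eta,1]$ such that, for
$$
\mathbf p=t(\beta,\eta I),\qquad\mathbf p'=(1-\delta)\mathbf p,
$$
each of $m_T$ and $m_W$ changes by at most $\omega=C\delta/\eta$ between $\mathbf p'$ and $\mathbf p$. Let $\mathcal D$ be the data at $\mathbf p'$. Put $M=\mathbb E[A\mid\mathcal D]$ and $Q=MM^\top$, and let $A'$ be an independent posterior sample.

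For a matrix $X$, let $X^\sharp$ be obtained by rounding each entry towards zero to a multiple of $\varepsilon=d^{-1/4}$. If $\|X\|_{\rm op}\le C$, then $X^\sharp$ has $O(k/\varepsilon^2)$ nonzero entries. It therefore takes at most $\exp(O(d^{3/2}\ln d))=e^{o(N)}$ values.

Take $X=AA'^\top-Q$, and let $V=\sqrt{\delta t\eta}\,W+Z$ be a fresh observation. Then
$$
I(A;V\mid\mathcal D)=I(A;V\mid\mathcal D,A')\le I(A;V\mid\mathcal D,A',X^\sharp)+o(N).
$$
The pair $(\mathcal D,V)$ is a degraded version of the data at $\mathbf p$. So (6) gives $\mathrm{mmse}(W\mid\mathcal D,A',X^\sharp)\ge N(m_W(\mathbf p')-\omega-o(1))$. Equivalently,
$$
\mathbb E\big\|\mathbb E[A\mid\mathcal D,A',X^\sharp]-M\big\|^2\le(\omega+o(1))k.
$$
The same bound holds with $A$ and $A'$ exchanged. Now
$$
\|X^\sharp\|^2\le\langle X^\sharp,X\rangle=\langle X^\sharp A',A-M\rangle+\langle (X^{\sharp})^\top M,A'-M\rangle.
$$
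Conditioning each term and applying Cauchy–Schwarz gives $\mathbb E\|X^\sharp\|^2\le C(\omega+o(1))k$.

For bounded $u,v$ we have $|g(u)-g(v)|\le C|u-v|(u^2+v^2)$. Hence $|\mathcal G(AA'^\top)-\mathcal G(Q)|\le C\varepsilon+C\|X^\sharp\|/\sqrt k$. Since $m_T(\mathbf p')=\mathbb E\|T'\|^2-\mathbb E\mathcal G(AA'^\top)$, we obtain
$$
m_T(\mathbf p)\ge g(1)-\mathbb E\mathcal G(Q)-C\sqrt\omega-o(1). \tag{13}
$$

*Step 4: concavity in a direction chosen from the data.* Define
$$
B_{ab}=\beta\,\mathrm{sign}(Q^\sharp_{ab})\,g'(|Q^\sharp_{ab}|),\qquad R=B_+,
$$
where $B_+$ is the positive part of the symmetric matrix $B$. The absolute row sums of $B$ are at most $C\sum_bQ_{ab}^2\le C$. So $R$ ranges over a deterministic family $\mathcal R$ of $e^{o(N)}$ positive semidefinite matrices of bounded norm.

For fixed $R_0\in\mathcal R$, concavity gives
$$
J(\mathbf p'+\delta(0,R_0))\ge(1-\delta)J(\mathbf p)+\delta J(0,R_0),\qquad J(\mathbf p)-J(\mathbf p')\ge\tfrac12\delta t\beta\,m_T(\mathbf p).
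$$
Let $i_{R_0}(\mathcal D)$ be the conditional information in $(\delta R_0)^{1/2}W+Z$. Its mean is $N[J(\mathbf p'+\delta(0,R_0))-J(\mathbf p')]$. Therefore
$$
\frac{\mathbb Ei_{R_0}}{\delta N}\ge\frac{t\beta}2m_T(\mathbf p)-J(\mathbf p)+J(0,R_0).
$$
On the other hand, (6) applied under the posterior gives
$$
\frac{i_{R_0}(\mathcal D)}{\delta N}\le\frac1{2k}\Big(\mathbb E\big[\langle R_0,AA^\top\rangle\mid\mathcal D\big]-\langle R_0,Q\rangle\Big).
$$
Lemma 9, Gaussian concentration and a union bound yield
$$
\mathbb E\max_{R_0\in\mathcal R}|i_{R_0}-\mathbb Ei_{R_0}|=o(N),\qquad\mathbb E\max_{R_0\in\mathcal R}|\langle R_0,AA^\top\rangle-\mathrm{tr}R_0|=o(k).
$$
We may thus substitute the random matrix $R$ for $R_0$:
$$
J(\mathbf p)\ge\frac{t\beta}2m_T(\mathbf p)+\mathbb E\Big[J(0,R)-\frac{\mathrm{tr}R}{2k}+\frac{\langle R,Q\rangle}{2k}\Big]-o(1). \tag{14}
$$

*Step 5: a matrix inequality.* For $b\ge0$, let $p(b)$ be the largest $p\in[0,1]$ with $\beta g'(p)\le b$. Then $p(0)=0$, and
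$$
\jmath(b)\ge\psi-\frac\beta2\big(g(1)-g(p(b))\big)+\frac b2\big(1-p(b)\big).
$$
This follows from the definition of $\psi$ when $b\le\beta g'(1)$, and from monotonicity of $\jmath$ otherwise.

Put $P=p(R)$, in the sense of functional calculus. Then $\langle R,P\rangle=\langle B,P\rangle$. Since $Q\succeq0$, we also have $\langle R,Q\rangle\ge\langle B,Q\rangle\ge\langle B,Q^\sharp\rangle$. By (11), the bracket in (14) is at least
$$
\psi-\frac\beta2g(1)+\frac1{2k}\Big[\beta\,\mathrm{tr}\,g(P)-\langle B,P-Q^\sharp\rangle\Big].
$$
For $\ell\ge2$,
$$
\mathrm{tr}P^\ell\ge\sum_a\big((P^2)_{aa}\big)^{\ell/2}\ge\sum_{a,b}|P_{ab}|^\ell,
$$
so $\mathrm{tr}\,g(P)\ge\sum_{a,b}g(|P_{ab}|)$. Moreover $B_{ab}$ is the derivative at $Q^\sharp_{ab}$ of the convex function $u\mapsto\beta g(|u|)$. Hence
$$
\beta\,\mathrm{tr}\,g(P)-\langle B,P-Q^\sharp\rangle\ge\beta\sum_{a,b}g(|Q^\sharp_{ab}|)\ge\beta k\,\mathcal G(Q)-C\varepsilon k.
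$$
Insert this and (13) in (14). The terms $g(1)-\mathbb E\mathcal G(Q)$ cancel up to $O(\eta)$, and $J(\beta,0)\ge J(\mathbf p)-C\eta$. We conclude that
$$
J(\beta,0)\ge\psi-C\eta-C\sqrt\omega-o(1).
$$
Let $d\to\infty$, then $\delta\to0$, then $\eta\to0$. ∎

**Proof of Lemma 7.** Here $A$ has its original Gaussian law. Let $\hat S=\mathbb E[S\mid Y,U]$. We have
$$
\iota_d(0,r)=\tfrac12\ln(1+r),\qquad\partial_\lambda\iota_d=\frac d{4N}\,\mathbb E\|S-\hat S\|^2.
$$
Polynomials are admissible estimators, which proves $\limsup\iota_d\le\iota$. Both regions (a) and (b) are stable under decreasing $\lambda$. By dominated convergence, it suffices to show that in these regions
$$
\inf_{\mathcal P}\limsup_{d\to\infty}\frac1d\,\mathbb E\|\hat S-\mathcal P(Y,U^\top U)\|^2=0. \tag{15}
$$

*Step 1: a criterion.* Call a map of matrices *regular* if it can be approximated by polynomials in its arguments and their transposes, in operator norm, uniformly in $d$, on every operator-norm bounded set. Continuous functions of a symmetric matrix are regular, and so are compositions of regular maps.

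Let $z$ be a tuple of matrices determined by $(A,U)$, with $\mathbb E\|z\|^2=O(d)$ and posterior density $\pi\propto e^{-dV}$. Suppose that on an event of the data of probability $1-e^{-cd}$, the matrices $Y,U$ have bounded operator norm and there are $\tilde V$ and $\tilde S$ such that:

1. $cI\preceq\nabla_z^2\tilde V\preceq CI$ everywhere, and $\tilde S$ is $C$-Lipschitz in $z$;
2. $\nabla_z\tilde V$ and $\tilde S$ are regular in $(z,Y,U)$;
3. the expectation of $\|\nabla V-\nabla\tilde V\|^2+\|S-\tilde S\|^2$ on this event is $o(d)$.

We claim that (15) then holds. The exceptional event contributes nothing, because all the matrices involved have polynomially bounded moments.

Let $\tilde\pi\propto e^{-d\tilde V}$. The logarithmic Sobolev and Talagrand inequalities for this strongly log-concave measure [20] give
$$
W_2^2(\pi,\tilde\pi)\le c^{-2}\int\|\nabla V-\nabla\tilde V\|^2\,d\pi,
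$$
which has expectation $o(d)$. Run the Langevin recursion
$$
z_0=0,\qquad z_{j+1}=z_j-h\nabla\tilde V(z_j)+\sqrt{2h/d}\;\xi_j,
$$
with independent standard Gaussian $\xi_j$. The dimension of $z$ is $O(d^2)$. By [22, Theorem 1], for small $h$,
$$
W_2(\mathrm{law}(z_j),\tilde\pi)\le(1-ch)^j\,W_2(\delta_0,\tilde\pi)+C\sqrt{hd}.
$$
Given $\epsilon>0$, we can therefore fix $h$ and $j$ independently of $d$ so that $\mathbb E_\xi\tilde S(z_j)$ is within $\epsilon\sqrt d$ of $\hat S$ in $L^2$.

The matrix $\tilde S(z_j)$ is regular in $Y$, $U$ and the finitely many $\xi_i/\sqrt d$. These have bounded operator norm outside an exponentially unlikely event. So we may replace $\tilde S(z_j)$ by a polynomial, at a further cost $\epsilon\sqrt d$.

Now integrate out the $\xi_i$ by Wick's formula. By the genus expansion [23], the result is a finite sum of words in $Y$ and $U^\top U$. Their coefficients are products of normalized traces of such words, powers of $k/d$, and nonpositive powers of $d$. These coefficients converge to constants in every $L^p$. This proves (15).

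*Step 2: the case $\gamma>2$.* Put $\Omega=U^\top U$. Choose $O\in O(k)$, depending on $U$, such that $OU=\binom{\Omega^{1/2}}0$. Write $OA=\binom{B}{B'}$, where $B$ is $d\times d$. Then $S=B^\top B+B'^\top B'$, and the posterior density of $(B,B')$ is proportional to $e^{-dV_0}$, where
$$
V_0(B,S)=\frac{1+r}2\,\mathrm{tr}S-\sqrt r\,\langle\Omega^{1/2},B\rangle+\frac14\|Y-\sqrt\lambda S\|^2.
$$
The map $B'\mapsto B'^\top B'$ sends Lebesgue measure on $(k-d)\times d$ matrices to the Wishart weight $\det(\cdot)^{(k-2d-1)/2}$. By the Schur complement formula, the posterior of $z=(B,S)$ therefore has potential
$$
V=V_0-\kappa_d\ln\det\mathcal L,\qquad\mathcal L=\begin{pmatrix}I&B\\B^\top&S\end{pmatrix}\succ0,\qquad\kappa_d=\frac{k-2d-1}{2d}\to\kappa=\frac{\gamma-2}2>0.
$$
The matrix $\mathcal L$ is affine in $z$ and $V_0$ is a convex quadratic, so $V$ is convex. The density vanishes to high order at the boundary of its support, as needed for the logarithmic Sobolev inequality in Step 1.

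Given $U$, the entries of $B'$ are independent $\mathcal N(0,1/(d(1+r)))$, and its aspect ratio tends to $\gamma-1>1$. So with probability $1-e^{-cd}$, the matrix $B'^\top B'$ is bounded below and $A$ is bounded in operator norm. The spectrum of $\mathcal L$ then lies in a fixed interval $[a,b]\subset(0,\infty)$.

Choose a smooth $\phi:\mathbb R\to\mathbb R$ with $\phi=-\ln$ near $[a,b]$ and $c\le\phi''\le C$ everywhere. Set
$$
\tilde V=V_0+\kappa\,\mathrm{tr}\,\phi(\mathcal L),\qquad\tilde S=S.
$$
The Hessian of $\mathrm{tr}\,\phi$ has the divided differences of $\phi'$ as its eigenvalues, and $\|\delta\mathcal L\|^2=2\|\delta B\|^2+\|\delta S\|^2$. This proves condition 1. Condition 2 is immediate.

When the spectrum of $\mathcal L$ is in $[a,b]$, we have $\|\nabla V-\nabla\tilde V\|\le C|\kappa_d-\kappa|\sqrt d$. The complementary event is exponentially unlikely, and the inverse Wishart matrix $(B'^\top B')^{-1}$ has polynomially bounded moments. This proves condition 3.

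*Step 3: the case $\lambda\le c_0(1+r)^{3/2}$.* Put $\vartheta=(1+r)^{-1/2}$ and $M=\sqrt r\,U/(1+r)$. Write $A=M+\vartheta z$, so that $z$ is independent of $U$ and has the same law as $A$. Set
$$
Y'=Y-\sqrt\lambda M^\top M,\qquad\mathcal Y(z)=Y'-\sqrt\lambda\,\vartheta\,(M^\top z+z^\top M).
$$
The posterior potential of $z$ is $V_0+V_1$, where
$$
V_0=\tfrac12\|z\|^2+\tfrac14\|\mathcal Y(z)\|^2,\qquad V_1=-\tfrac12\sqrt\lambda\,\vartheta^2\langle\mathcal Y(z),z^\top z\rangle+\tfrac14\lambda\vartheta^4\|z^\top z\|^2.
$$
Here $V_0$ is quadratic and $\nabla^2V_0\succeq I$. With probability $1-e^{-cd}$ we have $\|M\|_{\rm op}\le C$ and $\|Y'\|_{\rm op}\le C(1+\sqrt\lambda\vartheta)$, where $C$ depends only on $\gamma$. For $c_0\le1$, the numbers $\sqrt\lambda\vartheta^2$, $\lambda\vartheta^3$ and $\lambda\vartheta^4$ are all at most $\sqrt{c_0}$.

Let $\chi$ be smooth, odd and compactly supported, with $\chi(x)=x$ for $|x|\le\sqrt\gamma+2$. Define $\hat z$ as the upper right block of $\chi\big(\begin{smallmatrix}0&z\\z^\top&0\end{smallmatrix}\big)$. Writing $\chi$ as a Fourier integral gives
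$$
\|\hat z\|_{\rm op}\le C,\qquad\|\mathrm d\hat z[v]\|\le C\|v\|,\qquad\|\mathrm d^2\hat z[v,v]\|_{\rm tr}\le C\|v\|^2,
$$
where $\|\cdot\|_{\rm tr}$ is the trace norm. Hence the Hessian of $z\mapsto V_1(\hat z)$ has norm at most $C\sqrt{c_0}$, which is at most $1/2$ for small $c_0$. Take
$$
\tilde V(z)=V_0(z)+V_1(\hat z),\qquad\tilde S=(M+\vartheta\hat z)^\top(M+\vartheta\hat z).
$$
Condition 1 holds. Condition 2 follows by approximating $\chi$ by polynomials in $C^3$ on bounded intervals. Condition 3 holds because $\hat z=z$ in a neighbourhood of the true $z$, outside an exponentially unlikely event. ∎

**Proof of Lemma 8.** Rescale $U$ as $\sqrt r\,W+Z$. Given $S$, it is independent of $Y$. Conditioning on $S$ therefore lowers its differential entropy, and
$$
I(A;U\mid Y)\ge I(A;U\mid S)=\frac{rN}2-\mathbb E\,\mathrm{KL}\big(P_{U\mid S}\,\|\,\mathcal N(0,I)\big).
$$
Given $S$, the matrix $W$ is uniform on its $O(k)$-orbit. Bound the relative entropy by $\ln(1+\chi^2)$ and use concentration of Haar measure on each component of $O(k)$ [24]:
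$$
\mathrm{KL}\le\ln\mathbb E_O\,e^{r\,\mathrm{tr}(OWW^\top)}\le\frac{Cr^2}k\|WW^\top\|^2.
$$
Since $\mathbb E\|WW^\top\|^2=kd(k+d+1)$, the expectation of the right side is at most $C_1r^2N$. ∎

## References

1. J. Barbier, M. Dia, N. Macris, F. Krzakala, T. Lesieur, L. Zdeborová. Mutual information for symmetric rank-one matrix estimation: A proof of the replica formula. NeurIPS, 2016.
2. M. Lelarge, L. Miolane. Fundamental limits of symmetric low-rank matrix estimation. *Probab. Theory Relat. Fields*, 2019.
3. J. Barbier, F. Krzakala, N. Macris, L. Miolane, L. Zdeborová. Optimal errors and phase transitions in high-dimensional generalized linear models. *PNAS*, 2019.
4. B. Aubin, A. Maillard, J. Barbier, F. Krzakala, N. Macris, L. Zdeborová. The committee machine: Computational to statistical gaps in learning a two-layers neural network. NeurIPS, 2018.
5. H. Cui, F. Krzakala, L. Zdeborová. Bayes-optimal learning of deep random networks of extensive-width. ICML, 2023.
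6. F. Camilli, D. Tieplova, E. Bergamin, J. Barbier. Information-theoretic reduction of deep neural networks to linear models in the overparametrized proportional regime. COLT, 2025.
7. A. Maillard, E. Troiani, S. Martin, F. Krzakala, L. Zdeborová. Bayes-optimal learning of an extensive-width neural network from quadratically many samples. NeurIPS, 2024.
8. Y. Xu, A. Maillard, L. Zdeborová, F. Krzakala. Fundamental limits of matrix sensing: Exact asymptotics, universality, and applications. COLT, 2025.
9. J. Barbier, F. Camilli, M.-T. Nguyen, M. Pastore, R. Skerk. Statistical physics of deep learning: Optimal learning of a multi-layer perceptron near interpolation. arXiv:2510.24616.
10. M.-T. Nguyen, J. Barbier. Sharp feature-learning transitions and Bayes-optimal neural scaling laws in extensive-width networks. arXiv:2605.10395.
11. F. Pourkamali, J. Barbier, N. Macris. Matrix inference in growing rank regimes. *IEEE Trans. Inf. Theory*, 2024.
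12. A. Maillard, F. Krzakala, M. Mézard, L. Zdeborová. Perturbative construction of mean-field equations in extensive-rank matrix factorization and denoising. *J. Stat. Mech.*, 2022.
13. J. Barbier, N. Macris. The adaptive interpolation method: A simple scheme to prove replica formulas in Bayesian inference. *Probab. Theory Relat. Fields*, 2019.
14. H.-B. Chen, J.-C. Mourrat, J. Xia. Statistical inference of finite-rank tensors. *Ann. H. Lebesgue*, 2022.
15. G. Reeves. Conditional central limit theorems for Gaussian projections. ISIT, 2017.
16. J. Barbier, J. Ko, A. A. Rahman. A multiscale cavity method for sublinear-rank symmetric matrix factorization. arXiv preprint, 2024.
17. A. Guionnet, D. Shlyakhtenko. Free diffusions and matrix models with strictly convex interaction. *Geom. Funct. Anal.*, 2009.
18. D. Jekel. Conditional expectation, entropy, and transport for convex Gibbs laws in free probability. *Int. Math. Res. Not.*, 2022.
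19. G. Reeves, H. D. Pfister, A. Dytso. Mutual information as a function of matrix SNR for linear Gaussian channels. ISIT, 2018; D. P. Palomar, S. Verdú. Gradient of mutual information in linear vector Gaussian channels. *IEEE Trans. Inf. Theory*, 2006.
20. D. Bakry, I. Gentil, M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators*. Springer, 2014.
21. I. Nourdin, G. Peccati. *Normal Approximations with Malliavin Calculus*, Chapters 5 and 6. Cambridge, 2012.
22. A. S. Dalalyan, A. Karagulyan. User-friendly guarantees for the Langevin Monte Carlo with inaccurate gradient. *Stochastic Process. Appl.*, 2019.
23. J. A. Mingo, R. Speicher. *Free Probability and Random Matrices*. Springer, 2017; C. E. I. Redelmeier. Real second-order freeness and the asymptotic real second-order freeness of several real matrix models. *Int. Math. Res. Not.*, 2014.
24. E. S. Meckes. *The Random Matrix Theory of the Classical Compact Groups*. Cambridge, 2019.
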